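\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\SSS}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Id}{Id}

\title{Bourgeois contact structures:\\ strong fillings and the monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An open book supporting a contact structure on $M$ determines a Bourgeois contact structure on $M\times\TT^2$. We prove that in dimension $5$ this structure is strongly fillable if and only if the monodromy is isotopic to the identity.

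In every dimension, a strong filling forces the open book and its inverse to be tight. This decides strong fillability for all braid monodromies of the $A_m$ Milnor fibres. The same method gives Bourgeois structures with no weak filling in every odd dimension at least $5$.

For symplectically aspherical fillings, we show that the monodromy preserves the rank of Lagrangian Floer homology. It is also smoothly isotopic to the identity if the page is simply connected and of dimension at least $6$.
\end{abstract}

\tableofcontents

\section{Introduction}

A construction of Bourgeois \cite{Bo} turns an open book supporting a contact structure on a closed manifold $M$ into a contact structure on $M\times\TT^2$. The result depends on the open book, and not only on the contact structure of $M$. One would therefore like to read its properties off the monodromy.

Tightness is now understood. Bowden, Gironella and Moreno \cite{BGM} proved universal tightness in dimension $5$, and Avdek and Zhou \cite{AZ} proved tightness in all dimensions. Less is known about fillability. Trivial monodromy gives a fillable structure \cite{LMN}. In the other direction, the page injects into the rational homology of any strong filling \cite{BGM}, an obstruction developed further in \cite{BGMZ,Zh}. This obstruction does not detect homologically trivial monodromies. In \cite[Section 8]{BGM} it is asked whether a strong filling forces the monodromy to be trivial, at least smoothly, and whether Bourgeois structures are always weakly fillable. This paper addresses both questions.

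Throughout, $(\Sigma^{2n},\lambda)$ is a connected Liouville domain with $n\geq1$, and $\phi$ is an exact symplectomorphism equal to the identity near $\partial\Sigma$. We write $OBD(\Sigma,\phi)$ for the contact open book, of dimension $2n+1$, and $BO(\Sigma,\phi)$ for the Bourgeois manifold, of dimension $2n+3$. Fillings are compact and connected.

\medskip
\textbf{Fillability in dimension $5$.} Here the first question has a complete answer.

\begin{thmintro}[Classification]\label{A}
For every abstract open book $(\Sigma^2,\phi)$, the following are equivalent:
\begin{enumerate}
\item $BO(\Sigma,\phi)$ is strongly fillable;
\item $BO(\Sigma,\phi)$ is Stein fillable;
\item $\phi$ is isotopic to the identity relative to $\partial\Sigma$.
\end{enumerate}
\end{thmintro}

This contains the $5$-dimensional obstructions of \cite{BGM} for rational homology spheres, planar pages and stabilizations. It also covers the cases left open there, such as the Torelli group of a page with connected boundary and the commutator subgroup for a planar page.

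\medskip
\textbf{Fillability in higher dimensions.} Theorem~\ref{A} comes from the following obstruction, which holds in all dimensions and needs no semi-positivity assumption.

\begin{thmintro}[Tightness of the open book]\label{B}
If $BO(\Sigma,\phi)$ is strongly fillable, then $OBD(\Sigma,\phi)$ and $OBD(\Sigma,\phi^{-1})$ are both tight. More generally, neither admits a connected strong symplectic cobordism to a connected overtwisted contact manifold.
\end{thmintro}

The closest earlier result is due to Cardona and Gironella \cite{CG}. They show that if $OBD(\Sigma,\phi)$ is overtwisted, then $BO(\Sigma,\phi)$ has no \emph{semi-positive} weak filling whose symplectic class restricts on the boundary to a \emph{positive} multiple of the area class of $\TT^2$. The idea of passing from the Bourgeois structure to the product of the open book with a symplectic torus is theirs. We show that every strong filling can be perturbed into such a class, and we give a different argument that removes semi-positivity. In dimension $5$ semi-positivity is automatic, so there their result could replace our Section~\ref{sec:GW}.

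\medskip
\textbf{Braid monodromies.} Let $A_m^{2n}$ be the plumbing of a chain of $m$ copies of $D^*\SSS^n$. The Dehn--Seidel twists $\tau_1,\dots,\tau_m$ along the zero sections define a homomorphism $\rho$ from the braid group $Br_{m+1}$ to $\pi_0\mathrm{Symp}_c(A_m^{2n})$ \cite{KS}.

\begin{thmintro}[Braids]\label{C}
Let $n\geq2$, $m\geq1$ and $b\in Br_{m+1}$. Then $BO(A_m^{2n},\rho(b))$ is strongly fillable if and only if $b=1$.
\end{thmintro}

In particular, $BO(D^*\SSS^n,\tau^k)$ is strongly fillable only for $k=0$. Thus the group $BOFill(n)$ of \cite{BGM} is always trivial; the case of even $n$ was left open there. For $n=2$ the map $\rho$ is onto \cite{Wu}. Hence a Bourgeois $7$-manifold with page $A_m^4$ is strongly fillable exactly when its monodromy is symplectically isotopic to the identity.

\medskip
\textbf{Weak fillability.} The second question, also raised in \cite[Question 1.2(b)]{LMN}, has a negative answer. We use the notion of weak filling from \cite{MNW}.

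\begin{thmintro}[No weak fillings]\label{D}
Suppose that $M=OBD(\Sigma,\phi)$ has $H^1(M;\RR)=H^2(M;\RR)=0$, and that $OBD(\Sigma,\phi)$ and $OBD(\Sigma,\phi^{-1})$ are both overtwisted. Then $BO(\Sigma,\phi)$ is not weakly fillable. For every $n\geq1$ this applies to $BO(A_2^{2n},\tau_1\tau_2^{-1})$, a contact structure on $\SSS^{2n+1}\times\TT^2$.
\end{thmintro}

These examples are tight by \cite{BGM,AZ}. For $n=1$ the open book is that of the figure-eight knot.

\medskip
\textbf{Aspherical fillings.} If the symplectic form vanishes on $\pi_2$, we can constrain arbitrary monodromies in any dimension. Below, $HF$ is ungraded Lagrangian Floer homology over $\mathbb F_2$.

\begin{thmintro}[Aspherical case]\label{E}
Let $W$ be a symplectically aspherical strong filling of $BO(\Sigma^{2n},\phi)$.
\begin{enumerate}
\item If $n\geq2$ and $\pi_1(\Sigma)$ is free abelian, then $W$ is diffeomorphic to $\Sigma\times D^*\TT^2$, and $\phi$ is smoothly pseudo-isotopic to the identity relative to $\partial\Sigma$. If $n\geq3$ and $\Sigma$ is simply connected, then $\phi$ is smoothly isotopic to the identity relative to $\partial\Sigma$.
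\item For any $\Sigma$, and all closed exact Lagrangians $L,L'$ in its interior,
\[\dim HF(\phi(L),L')=\dim HF(L,L').\]
\end{enumerate}
\end{thmintro}

In dimensions at least $7$ we do not answer the first question in full. Section~\ref{sec:open} describes what remains.

\medskip
\textbf{Outline of the proofs.}

\textsc{Strong and weak fillings.} The forms $dq_1,dq_2$ of the torus extend as closed forms over any strong filling. Adding a small multiple of their product to the symplectic form lets us deform the end into the product of the symplectization of $M$ with a symplectic torus. Any cobordism starting at $M$, multiplied by the torus, can then be attached. If $M$ is overtwisted, we attach one that ends at a standard sphere and a second component. A count of projective lines, as in McDuff's work \cite{McD}, then contradicts Gromov's non-squeezing argument \cite{Gr}. Obstructing fillings by such cobordisms is an established strategy; see \cite{MNW,Zh}.

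The Bourgeois manifold does not distinguish $\phi$ from $\phi^{-1}$, whereas tightness of the open book does. Right-veering \cite{HKM} and the Dehornoy order \cite{De} turn this asymmetry into Theorems~\ref{A} and~\ref{C}.

\textsc{Aspherical fillings.} We apply the homology computation of \cite{BGM} to finite covers of the filling, and then use the $s$-cobordism theorem, as in \cite{BGZ,BGM}. For Floer homology, we carry $L\times\TT^2$ once around the binding and cancel the flux with the extended forms.

\section{The Bourgeois construction}\label{sec:BO}

Write $M=OBD(\Sigma,\phi)=(B\times\DD^2)\cup\Sigma_\phi$. Here $B=\partial\Sigma$, and $\Sigma_\phi$ is the quotient of $\Sigma\times[0,2\pi]$ by $(x,2\pi)\sim(\phi(x),0)$. We use the usual contact form $\alpha$ and map $\Phi=(\Phi_1,\Phi_2)\colon M\to\DD^2$, as in \cite[Section 2]{BGM}.
\begin{itemize}
\item On $\Sigma_\phi$ we have $\Phi=e^{i\theta}$. The form $\alpha$ restricts to each page as $\lambda$ plus an exact form, and equals $\lambda+\kappa\,d\theta$ near $\theta=0$, for a constant $\kappa>0$.
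\item On $B\times\DD^2$ we have $\alpha=h_1(r)\lambda|_B+h_2(r)d\theta$ and $\Phi=\varrho(r)e^{i\theta}$. Here $h_1>0$, $h_1'<0$ for $r>0$, $\varrho'\geq0$, and $\varrho=r$ near $0$.
\end{itemize}
The Bourgeois form on $M\times\TT^2$ is
\[\beta=\alpha+\Phi_1\,dq_1-\Phi_2\,dq_2 .\]
Up to isotopy, its kernel depends only on the contact open book \cite[Section 2]{LMN}.

Define functions $P,Q$ on $M$ by
\begin{align*}
n\,\alpha\wedge d\alpha^{n-1}\wedge d\Phi_1\wedge d\Phi_2&=P\,\alpha\wedge d\alpha^n,\\
(\Phi_1d\Phi_2-\Phi_2d\Phi_1)\wedge d\alpha^n&=Q\,\alpha\wedge d\alpha^n.
\end{align*}
The first form vanishes on $\Sigma_\phi$. On $B\times\DD^2$ it equals $nh_1^n\varrho\varrho'\,\lambda\wedge d\lambda^{n-1}\wedge dr\wedge d\theta$. The second is $|\Phi|^2d\theta\wedge d\alpha^n$, and $d\alpha$ is a positive symplectic form on the pages. Hence
\begin{equation}\label{eq:PQ}
P\geq0,\qquad Q\geq0 .
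\end{equation}
By van Kampen's theorem, the inclusion of a page induces a surjection $\pi_1(\Sigma)\to\pi_1(M)$.

We use the following two results.

\begin{theorem}[Lisi--Marinkovi\'c--Niederkr\"uger {\cite[Theorems A(b) and B]{LMN}}]\label{LMN}
If $\Sigma$ is Weinstein, then $BO(\Sigma,\Id)$ is Stein fillable. For any $(\Sigma,\phi)$ there is a contactomorphism $BO(\Sigma,\phi)\to BO(\Sigma,\phi^{-1})$, and it reverses the sign of $[dq_1\wedge dq_2]$.
\end{theorem}

The sign can be read off their construction. For large $C$, the form $\alpha_-=\alpha-C(\Phi_1d\Phi_2-\Phi_2d\Phi_1)$ and the map $(\Phi_1,-\Phi_2)$ represent the open book with monodromy $\phi^{-1}$. The map
\[(x,q_1,q_2)\mapsto(x,\;q_1+C\Phi_2,\;-q_2-C\Phi_1)\]
pulls its Bourgeois form $\alpha_-+\Phi_1dq_1+\Phi_2dq_2$ back to $\beta$.

\begin{theorem}[Bowden--Gironella--Moreno \cite{BGM}]\label{BGM}
Let $W$ be a strong filling of $BO(\Sigma,\phi)$.
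\begin{enumerate}
\item[(a)] For every linear circle $\SSS^1_x\subset\TT^2$, the inclusion $\Sigma\times\SSS^1_x\hookrightarrow W$ is injective on rational homology.
\item[(b)] If $W$ is symplectically aspherical, then $\Sigma\times\TT^2\hookrightarrow W$ is an isomorphism on integral homology and a surjection on $\pi_1$.
\end{enumerate}
\end{theorem}

Part (a) is \cite[Theorem B]{BGM} for the convex splitting of \cite[Section 6.3]{BGM}. The positive region of that splitting is $\Sigma\times D^*\SSS^1_x$, which deformation retracts onto a copy of $\Sigma\times\SSS^1_x$ in its connected boundary. Part (b) is \cite[Theorems C and D]{BGM}.

\section{From strong fillings to product fillings}\label{sec:product}

\begin{definition}
Let $(Y,\xi)$ be a closed, possibly disconnected, contact manifold. A \emph{product filling} of $Y$ is a compact connected symplectic manifold with boundary $Y\times\TT^2$ and with a collar
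\[\big((1-\delta,1]\times Y\times\TT^2,\ d(t\alpha_Y)+c\,dq_1\wedge dq_2\big),\]
where $\alpha_Y$ is a contact form for $\xi$ and $c>0$.
\end{definition}

The goal of this section is the following statement.

\begin{proposition}\label{prop:product}
If $BO(\Sigma,\phi)$ is strongly fillable, then $OBD(\Sigma,\phi)$ has a product filling.
\end{proposition}

\begin{lemma}\label{lem:extend}
For any strong filling $W$ of $BO(\Sigma,\phi)$, there are closed $1$-forms $a_1,a_2$ on $W$ equal to $dq_1,dq_2$ on a collar of the boundary.
\end{lemma}

\begin{proof}
It suffices to show that $dq_1$ and $dq_2$ vanish on the kernel of the map $H_1(M\times\TT^2;\QQ)\to H_1(W;\QQ)$. Let $u+v$ lie in this kernel, with $u\in H_1(M;\QQ)$ and $v\in H_1(\TT^2;\QQ)$. Then $v$ is a rational multiple of the class of a linear circle $\SSS^1_x$, and $u$ lifts to a class $\tilde u\in H_1(\Sigma;\QQ)$. The class $\tilde u+v\in H_1(\Sigma\times\SSS^1_x;\QQ)$ vanishes in $W$. By Theorem~\ref{BGM}(a) it is zero, so $v=0$.
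\end{proof}

\begin{lemma}\label{lem:straighten}
Let $(W,\omega)$ be a compact connected symplectic manifold with boundary $M\times\TT^2$. Suppose that $\omega=d(t\beta)+c\,dq_1\wedge dq_2$ on a collar $(t_0-\delta,t_0]\times M\times\TT^2$, where $t_0>0$ and $c>0$. Then $M$ has a product filling.
\end{lemma}

\begin{proof}
Given a function $\sigma(t)$, put $F_i=\sigma\Phi_i$. On $[t_0,\infty)\times M\times\TT^2$ consider the closed form
\[\Omega=d(t\alpha)+dF_1\wedge dq_1-dF_2\wedge dq_2+c\,dq_1\wedge dq_2 .\]
Its top power is
\[\Omega^{n+2}=(n+2)\Big(c\,(d(t\alpha))^{n+1}+(n+1)\,dF_1\wedge dF_2\wedge(d(t\alpha))^n\Big)\wedge dq_1\wedge dq_2 .\]
Substitute
\[dF_1\wedge dF_2=\sigma^2\,d\Phi_1\wedge d\Phi_2+\sigma\sigma'\,dt\wedge(\Phi_1d\Phi_2-\Phi_2d\Phi_1)\]
to obtain
\[\Omega^{n+2}=(n+1)(n+2)\,t^n\Big(c+\frac{\sigma^2}{t}P+\sigma\sigma'Q\Big)\,dt\wedge\alpha\wedge d\alpha^n\wedge dq_1\wedge dq_2 .\]
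Choose $\sigma\geq0$ with $\sigma=t$ near $t_0$ and $\sigma=0$ for large $t$. Since $c>0$, we can make $\sigma$ decrease so slowly that $\sigma\sigma'\max Q>-c$ everywhere. By \eqref{eq:PQ}, $\Omega$ is then symplectic. It extends $\omega$, and it equals $d(t\alpha)+c\,dq_1\wedge dq_2$ for large $t$. Truncating at a large value of $t$ gives a product filling.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:product}]
Let $(W,\omega)$ be a strong filling. After attaching a piece of the symplectization, we may assume that $\omega=d(t\beta)$ on a collar. Take $a_1,a_2$ from Lemma~\ref{lem:extend}. As $W$ is compact, $\omega+c\,a_1\wedge a_2$ is symplectic for small $c>0$. Lemma~\ref{lem:straighten} applies to this form.
\end{proof}

Product fillings can be carried along cobordisms.

\begin{lemma}\label{lem:cob}
If a connected contact manifold $Y$ has a product filling, and $C$ is a connected strong symplectic cobordism from $Y$ to $Y'$, then $Y'$ has a product filling.
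\end{lemma}

\begin{proof}
Rescale $C$ so that the contact form on its concave end is $f\alpha_Y$ with $f>1$. Attach the region $\{1\leq t\leq f\}$ of the symplectization of $Y$ below $C$. Multiply the result by $(\TT^2,c\,dq_1\wedge dq_2)$ and glue it to the given product filling.
\end{proof}

\section{Obstructions to product fillings}\label{sec:GW}

\begin{proposition}\label{prop:OT}
A closed connected overtwisted contact manifold $Y^{2n+1}$, with $n\geq1$, has no product filling.
\end{proposition}

The proof uses the genus-zero Gromov--Witten invariants $\langle Q_1,Q_2\rangle_A\in\QQ$ of an arbitrary closed symplectic manifold \cite{FO,HWZ}. Here $Q_1,Q_2$ are closed oriented submanifolds, and the invariant depends only on their homology classes. We need two standard properties. Fix a compatible almost complex structure $J$, and consider the genus-zero stable $J$-holomorphic maps in the class $A$ whose two marked points lie on $Q_1$ and $Q_2$.
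\begin{itemize}
\item If there are none, the invariant is zero.
\item If there is exactly one, and it is an embedded sphere cut out transversely, the invariant is $\pm1$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:OT}]
Suppose that $Y$ has a product filling.

\medskip
\textbf{Step 1: a closed symplectic manifold.} Eliashberg and Murphy \cite[Theorem 1.1 and Remark 1.3]{EM} construct a connected Liouville cobordism from an overtwisted contact manifold to any non-empty, possibly disconnected, contact manifold of the same dimension. For $4$-dimensional cobordisms, one component of the convex end must be overtwisted. So for every $n\geq1$ there is such a cobordism from $Y$ to $(\SSS^{2n+1},\xi_{std})\sqcup Y$. By Lemma~\ref{lem:cob}, this disjoint union has a product filling. We close up its two ends, multiplying every piece that we attach by the symplectic torus.

At the first end, extend the collar until it reaches a large round sphere in $\mathbb C^{n+1}$. Then attach the complement of the corresponding ball in $\CP^{n+1}$. Let $a$ be the area of a line in this $\CP^{n+1}$.

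At the second end, attach a piece of the symplectization of $Y$ long enough to contain a standard ball $B(r)$ with $\pi r^2>a$. This is possible because the Liouville flow enlarges any small Darboux ball. Then attach a suitably rescaled concave cap for $Y$. Such a cap exists by \cite{EH} if $n=1$, and by \cite[Section 1]{EM} if $n\geq2$.

The result is a closed connected symplectic manifold $Z^{2n+4}$. It contains $B(r)\times\TT^2$ and the hypersurface $D=\CP^n\times\TT^2$, where $\CP^n$ is the hyperplane at infinity. Choose a compatible $J$ that is the standard product complex structure near $D$ and on $B(r)\times\TT^2$.

\medskip
\textbf{Step 2: a non-zero invariant.} Let $A$ be the class of a line in $\CP^n\times\{pt\}$. It has area $a$, and $A\cdot D=1$ and $c_1(A)=n+2$. Fix distinct points $x_0,x_1\in\CP^n$ and a point $q\in\TT^2$, and put
\[Q_1=\{x_0\}\times\TT^2,\qquad Q_2=\{(x_1,q)\}.\]
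The space of two-pointed spheres in the class $A$ has virtual dimension $4n+6$, which is the sum of the codimensions of $Q_1$ and $Q_2$.

Let $u$ be a stable map satisfying these constraints. Its image contains two distinct points of $D$, while $A\cdot D=1$. By positivity of intersections, some non-constant component lies in $D$. That component is constant in $\TT^2$ and has positive degree in $\CP^n$, so its area is at least $a$. It is therefore the only non-constant component, and it has degree one. The two marked points have different images, so stability excludes constant components. Thus $u$ is the sphere $\ell\times\{q\}$, where $\ell$ is the line through $x_0$ and $x_1$.

Near this sphere $J$ is integrable, and
\[u^*TZ=\mathcal O(2)\oplus\mathcal O(1)^{\oplus n}\oplus\mathcal O,\]
where the last summand is tangent to $\TT^2$. The constraints require sections to vanish at both marked points in the first $n+1$ summands, and at one marked point in the last. This gives the bundle $\mathcal O\oplus\mathcal O(-1)^{\oplus(n+1)}$, whose $H^1$ vanishes. So $u$ is cut out transversely, and $\langle Q_1,Q_2\rangle_A\neq0$.

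\medskip
\textbf{Step 3: the contradiction.} As $Z$ is connected, we may move $Q_2$ to the point $(0,q)\in B(r)\times\TT^2$. Hence a non-constant $J$-holomorphic sphere $v$ of area at most $a$ passes through $(0,q)$. Let $U$ be a component of $v^{-1}(\operatorname{int}B(r)\times\TT^2)$ containing a preimage of this point. Let $v_1\colon U\to\operatorname{int}B(r)$ be the projection of $v$, which is holomorphic and proper.

If $v_1$ were constant, then $U$ would be the whole sphere. Then $v$ would be a holomorphic map from $\SSS^2$ to $\TT^2$, hence constant. So $v_1$ is non-constant and passes through $0$. By the monotonicity inequality, its area is at least $\pi r^2$. The projection of $v|_U$ to $\TT^2$ has non-negative area. Therefore $a\geq\pi r^2$, contrary to the choice of $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
By Theorem~\ref{LMN}, both $BO(\Sigma,\phi)$ and $BO(\Sigma,\phi^{-1})$ are strongly fillable. By Proposition~\ref{prop:product}, both open books have product fillings. The conclusion follows from Lemma~\ref{lem:cob} and Proposition~\ref{prop:OT}.
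\end{proof}

\section{Applications to fillability}

\subsection{Dimension $5$}

A diffeomorphism $h$ of an oriented surface, fixing the boundary pointwise, is \emph{right-veering} if every properly embedded oriented arc $\gamma$ satisfies one of two conditions. Either $h(\gamma)$ is isotopic to $\gamma$ relative to its endpoints, or, after minimizing intersections, $h(\gamma)$ leaves the initial point to the right of $\gamma$. By Honda, Kazez and Mati\'c \cite[Theorem 1.1]{HKM}, every open book supporting a tight contact $3$-manifold has right-veering monodromy.

\begin{proof}[Proof of Theorem~\ref{A}]
Theorem~\ref{LMN} gives (3)$\Rightarrow$(2), and (2)$\Rightarrow$(1) is clear.

Assume (1). By Theorem~\ref{B}, both $\phi$ and $\phi^{-1}$ are right-veering. Suppose that $\phi(\gamma)$ is not isotopic to $\gamma$ for some arc $\gamma$. Then $\phi(\gamma)$ lies strictly to the right of $\gamma$. Applying $\phi^{-1}$ shows that $\gamma$ lies strictly to the right of $\phi^{-1}(\gamma)$, which is impossible because $\phi^{-1}$ is right-veering.

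So $\phi$ fixes every arc up to isotopy relative to its endpoints. Apply this to a system of disjoint arcs cutting $\Sigma$ into a disc. The Alexander method \cite[Section 2.3]{FM} then gives (3).
\end{proof}

\subsection{Braid monodromies}

Let $n\geq2$. Suppose that $\Sigma$ is obtained from a Liouville domain $\Sigma_0$ by attaching a Weinstein $n$-handle along the Legendrian boundary of a Lagrangian disc. Let $S$ be the Lagrangian sphere formed by this disc and the core of the handle. We use two facts.
\begin{itemize}
\item If $\psi$ is supported in $\Sigma_0$, the negative stabilization $OBD(\Sigma,\psi\tau_S^{-1})$ is overtwisted \cite[Theorem 1.1]{CMP}.
\item For any $\psi,\psi'$, Legendrian surgery along $S$ in a page gives a Weinstein cobordism from $OBD(\Sigma,\psi\psi')$ to $OBD(\Sigma,\psi\tau_S\psi')$ \cite{vK}.
\end{itemize}

\begin{proposition}\label{prop:word}
Let $\phi=\psi_0\tau_S^{e}\psi_1\cdots\tau_S^{e}\psi_k$, where $k\geq1$, the sign $e=\pm1$ is the same in every factor, and each $\psi_i$ is supported in $\Sigma_0$. Then $BO(\Sigma,\phi)$ is not strongly fillable.
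\end{proposition}

\begin{proof}
One of $\phi$ and $\phi^{-1}$ has this form with $e=-1$. Cancel all but one of its factors $\tau_S^{-1}$ by Legendrian surgeries. This gives a Weinstein cobordism to an open book whose monodromy is conjugate to $\psi\tau_S^{-1}$, with $\psi$ supported in $\Sigma_0$. That open book is overtwisted, so Theorem~\ref{B} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
The case $b=1$ follows from Theorem~\ref{LMN}. Let $b\neq1$. By Dehornoy's theorem \cite{De}, $b$ is represented by a non-empty word in the standard generators such that the generator of lowest index, say $j$, occurs with only one sign.

Let $S$ be the $j$-th zero section of the plumbing. Remove from $A_m^{2n}$ a neighbourhood of a cotangent fibre of $S$, chosen away from the other spheres. This leaves a Weinstein domain $\Sigma_0$ which contains the other spheres and meets $S$ in a Lagrangian disc. The removed neighbourhood is an $n$-handle attached along the boundary of that disc. The twists $\tau_i$ with $i\neq j$ can be supported in $\Sigma_0$, so Proposition~\ref{prop:word} applies to $\rho(b)$.
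\end{proof}

\subsection{Weak fillings}

\begin{proof}[Proof of Theorem~\ref{D}]
Let $(W,\omega)$ be a weak filling. By the K\"unneth formula, $\omega$ restricts on the boundary to the class $c\,[dq_1\wedge dq_2]$ for some $c\in\RR$. By Theorem~\ref{LMN}, we may assume $c\geq0$ after replacing $\phi$ with $\phi^{-1}$ if necessary.

By \cite[Lemma 2.10]{MNW}, the form of a weak filling extends symplectically over a cylindrical end so as to equal $\omega'+d(t\beta)$ for large $t$. Here $\omega'$ is any chosen closed $2$-form on the boundary in the class of $\omega$. Take $\omega'=c\,dq_1\wedge dq_2$.

If $c=0$, we obtain a strong filling, which contradicts Theorem~\ref{B}. If $c>0$, Lemma~\ref{lem:straighten} gives a product filling of an overtwisted manifold, which contradicts Proposition~\ref{prop:OT}.

Finally, $(A_2^{2n},\tau_1\tau_2^{-1})$ and its inverse $(A_2^{2n},\tau_2\tau_1^{-1})$ are both negative stabilizations of the open book $(D^*\SSS^n,\tau)$ of the standard sphere. Both therefore give overtwisted structures on $\SSS^{2n+1}$, by \cite{CMP} for $n\geq2$ and by \cite{HKM} for $n=1$.
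\end{proof}

\section{Symplectically aspherical fillings}

In this section $(W,\omega)$ is a symplectically aspherical strong filling of $BO(\Sigma,\phi)$. We write $j\colon\Sigma\times\TT^2\hookrightarrow W$ for the inclusion, and $I=[0,1]$.

\subsection{The smooth mapping class}

A diffeomorphism $f$ of $X$ is \emph{pseudo-isotopic to the identity relative to $\partial X$} if some diffeomorphism of $X\times I$ equals $f$ on $X\times\{1\}$ and the identity on $(X\times\{0\})\cup(\partial X\times I)$. We will use that the Whitehead group of a free abelian group vanishes \cite{BHS}.

\begin{lemma}\label{lem:he}
If $\pi_1(\Sigma)$ is free abelian, then $j$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
The group $G=\pi_1(\Sigma\times\TT^2)$ is free abelian. By Theorem~\ref{BGM}(b), $j$ is onto on $\pi_1$ and injective on $H_1$, so it identifies $G$ with $\pi_1(W)$. Since $G$ surjects onto $\pi_1(\partial W)$, it is identified with that group too. Let $C_*$ be the cellular chain complex of the universal cover of the pair $(W,\Sigma\times\TT^2)$. It is a bounded complex of finitely generated free modules over the Noetherian ring $R=\ZZ[G]$.

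For $k\geq1$, let $W_k$ be the cover corresponding to $kG$. It is an aspherical filling of a product $M_k\times\TT^2$ with contact form $\alpha+k(\Phi_1dq_1-\Phi_2dq_2)$. This is a Bourgeois form for the lifted open book on $M_k$, whose page is the corresponding cover of $\Sigma$. By Theorem~\ref{BGM}(b), the complex $C_*\otimes_R\ZZ[G/kG]$ is acyclic. Being bounded and free, it is contractible.

For any maximal ideal $\mathfrak m\subset R$, the field $R/\mathfrak m$ is finite. So $R\to R/\mathfrak m$ factors through some $\ZZ[G/kG]$, and $C_*\otimes_RR/\mathfrak m$ is acyclic. If $H_i(C_*)$ were the lowest non-zero homology group, we would have
\[H_i(C_*)\otimes_RR/\mathfrak m=H_i(C_*\otimes_RR/\mathfrak m)=0\]
for every $\mathfrak m$. This contradicts Nakayama's lemma. So $C_*$ is acyclic, and Whitehead's theorem applies.
\end{proof}

The next lemma is a standard way of removing a circle factor.

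\begin{lemma}\label{lem:unwrap}
Let $X$ be a compact connected manifold with $\dim X\geq4$, non-empty boundary and free abelian fundamental group. Let $f$ be a diffeomorphism equal to the identity near $\partial X$. If $f\times\Id_{\SSS^1}$ is pseudo-isotopic to the identity relative to the boundary, then so is $f$.
\end{lemma}

\begin{proof}
Lift the pseudo-isotopy to a diffeomorphism $F$ of $X\times I\times\RR$ that is the identity over $(X\times\{0\})\cup(\partial X\times I)$. Since $\partial X\neq\emptyset$, the lift equals $f\times\Id$ over $X\times\{1\}$. In particular, $F$ preserves the $\RR$-coordinate along the boundary.

Put $N_s=X\times I\times\{s\}$. For large $s$, let $H$ be the region between $N_{-s}$ and $F(N_0)$. Its side boundary is $\partial(X\times I)\times[-s,0]$. Extending $H$ up to $N_s$ gives a product. So does extending it down to $F(N_{-s'})$ for $s'\gg s$. Hence $H$ is an $h$-cobordism, of dimension at least $6$.

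By the $s$-cobordism theorem, the product structure on the side boundary extends over $H$. This gives a diffeomorphism $g\colon F(N_0)\to X\times I$ that agrees with the projection along the boundary. The required pseudo-isotopy is $g\circ F|_{N_0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{E}(1)]
Cut $M$ along two opposite pages. This presents $M$ as the union of two copies $E_+,E_-$ of $\Sigma\times I$, with corners rounded. They are glued by the diffeomorphism $\hat\phi$ of $\partial(\Sigma\times I)$ that equals $\phi$ on $\Sigma\times\{1\}$ and the identity elsewhere.

By Lemma~\ref{lem:he}, both inclusions $E_\pm\times\TT^2\hookrightarrow W$ are homotopy equivalences. So $W$ is an $h$-cobordism between $E_+\times\TT^2$ and $E_-\times\TT^2$. Its side boundary is a bicollar of their common boundary in $\partial W$.

The $s$-cobordism theorem gives $W\cong E_+\times\TT^2\times I\cong\Sigma\times D^*\TT^2$, relative to $E_+\times\TT^2$ and to the bicollar. On the other end it gives a diffeomorphism $E_-\times\TT^2\to E_+\times\TT^2$ that extends the gluing map $\hat\phi\times\Id$. This is a pseudo-isotopy from the identity to $\phi\times\Id_{\TT^2}$.

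Apply Lemma~\ref{lem:unwrap} first to $X=\Sigma\times\SSS^1$ and then to $X=\Sigma$. It follows that $\phi$ is pseudo-isotopic to the identity relative to $\partial\Sigma$. For compact simply connected manifolds of dimension at least $6$, pseudo-isotopy relative to the boundary implies isotopy relative to the boundary, by Cerf's theorem \cite{Ce,HW}. This gives the last assertion.
\end{proof}

\subsection{The action on Floer homology}

\begin{proof}[Proof of Theorem~\ref{E}(2)]
By Theorem~\ref{BGM}(b), the restriction $H^2(W;\RR)\to H^2(\partial W;\RR)$ is injective, so $\omega$ is exact. The restriction on $H^1$ is an isomorphism, because $H^1(\partial W;\RR)$ injects into $H^1(\Sigma\times\TT^2;\RR)$. Hence $\omega$ has a primitive equal to $t\beta$ near the boundary. After rescaling, we complete $W$ to a Liouville manifold $(\widehat W,\Lambda)$ with $\Lambda=t\beta$ on the end $[1,\infty)\times M\times\TT^2$. Extend the forms $a_i$ of Lemma~\ref{lem:extend} by $dq_i$.

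\medskip
\textbf{Step 1: a product chart.} Write $t\cdot x$ for the image of $x$ under the time-$\log t$ Liouville flow of the completion $\widehat\Sigma$. For $t>1$, $x\in\operatorname{int}\Sigma$ and $\theta$ near $0$, consider the map to $\widehat\Sigma\times T^*\TT^2$ given by
\[(t,x,\theta,q)\mapsto\Big(t\cdot x,\ \ p=t(\cos\theta,-\sin\theta),\ \ q'=q+\kappa(\sin\theta,\cos\theta)\Big).\]
It pulls $\lambda+p\,dq'$ back to $t\beta$. So it identifies an open subset of $\widehat W$ with an open set $U\subset\widehat\Sigma\times T^*\TT^2$.

For $s>1$, let $T_s\subset T^*\TT^2$ be the torus $\{p=(s,0)\}$. As $s\to\infty$, the set $U$ contains arbitrarily large neighbourhoods of $\Sigma\times T_s$. For every closed exact Lagrangian $K\subset\operatorname{int}\Sigma$, the Lagrangian $K\times T_s$ is exact for the primitive $\Lambda_s=\Lambda-sa_1$.

We claim that, for large $s$,
\begin{equation}\label{eq:local}
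HF_{\widehat W}(K\times T_s,L'\times T_s)\cong HF(K,L')\otimes H_*(\TT^2;\mathbb F_2).
\end{equation}
Perturb the second Lagrangian, factor by factor, to make the intersection transverse. Use a regular product almost complex structure on a large neighbourhood of $\Sigma\times T_s$ in $U$. After translating in $p$, all these data are independent of $s$. So are the action differences between intersection points, and these bound the energy of every Floer strip in $\widehat W$. By monotonicity, the strips stay in the product neighbourhood once it is large enough. The K\"unneth formula now gives \eqref{eq:local}.

\medskip
\textbf{Step 2: moving around the binding.} For $\theta\in[0,2\pi]$, let $\iota_\theta\colon\Sigma\to M$ be the inclusion of the page at angle $\theta$, so that $\iota_{2\pi}=\iota_0\circ\phi$. Put
\[\mathbf L_\theta=\{s\}\times\iota_\theta(L)\times\TT^2,\qquad b_\theta=s\big((\cos\theta-1)\,a_1-\sin\theta\;a_2\big).\]
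Then $\mathbf L_\theta$ is Lagrangian, and $\Lambda_s-b_\theta$ is exact on it.

Define $Z_\theta$ by $\omega(Z_\theta,\cdot)=-b_\theta$. This symplectic vector field is complete, since it is bounded on the end for a cylindrical metric. Its time-one map $\Psi_\theta$ satisfies $\Psi_\theta^*\Lambda_s=\Lambda_s-b_\theta$ up to an exact form. Also $\Psi_0=\Psi_{2\pi}=\Id$.

Hence $\Psi_\theta(\mathbf L_\theta)$ is an isotopy of closed $\Lambda_s$-exact Lagrangians. It runs from $(s\cdot L)\times T_s$ to $(s\cdot\phi(L))\times T_s$. Shrinking the first factors by the Liouville flow gives further exact isotopies inside $U$. So $L\times T_s$ and $\phi(L)\times T_s$ are related by a compactly supported Hamiltonian isotopy of $\widehat W$. The result follows from \eqref{eq:local}, applied to $K=L$ and to $K=\phi(L)$.
\end{proof}

\section{Further discussion and open questions}\label{sec:open}

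In dimensions at least $7$, the question of \cite{BGM} on smooth triviality is answered above for braid monodromies with arbitrary strong fillings. It is also answered for aspherical fillings when the page is simply connected and of dimension at least $6$. The proof of Theorem~\ref{E}(1) relies on knowing the homotopy type of the filling, which already changes under a blow-up.

\begin{question}
Do the conclusions of Theorem~\ref{E} about $\phi$ hold for all strong fillings?
\end{question}

Even for aspherical fillings, the argument produces only a pseudo-isotopy, and it gives no symplectic isotopy.

\begin{question}
Is there a page of dimension at least $4$, with a monodromy not symplectically isotopic to the identity, whose Bourgeois manifold is Liouville fillable?
\end{question}

The cohomological hypothesis of Theorem~\ref{D} makes the class of a weak filling on the boundary a multiple of $[dq_1\wedge dq_2]$. We do not know whether it is needed.

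\begin{question}
If $BO(\Sigma,\phi)$ is weakly fillable, must one of $OBD(\Sigma,\phi)$ and $OBD(\Sigma,\phi^{-1})$ be tight? Must one of them be weakly fillable?
\end{question}

\end{document}
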